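\documentclass{amsart}
\usepackage{amsthm,amssymb}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\Ss}{\mathbf{S}}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\GG}{\mathcal G}
\newcommand{\Aa}{\mathcal A}
\newcommand{\EE}{\mathcal E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\avg}[1]{\langle\!\langle #1\rangle\!\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem1'}{Theorem 1$'$}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}

\begin{document}

\title[Least Density of Area-Minimizing Cones]{The Least Density of an Area-Minimizing Cone\\ with Given Topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that an area-minimizing hypercone in $\RR^n$ has an isolated singularity, and that a component of its complement has nontrivial $k^{\rm th}$ homotopy group, where $k\le (n-2)/2$. For all but finitely many $n$, we show that its density is at least that of the Simons' cone $C_{k,n-2-k}$, with equality only for that cone. In every dimension, the density exceeds the bound of Ilmanen and White by a universal constant unless the cone is a Simons' cone. The proofs combine mean curvature flow with a dimension-free rigidity theorem for quadrics.
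\end{abstract}

\maketitle

This paper determines, in all but finitely many dimensions, how small the density of an area-minimizing hypercone can be when a given homotopy group of its complement is nontrivial. Throughout, $C$ is an area-minimizing hypercone in $\RR^n$ with an isolated singularity at the origin. Its density $\Theta(C)$ is the area of its intersection with the unit ball $\BB$, divided by the area of the unit $(n-1)$-disk. For $k\ge1$, we call $C$ \emph{$k$-nontrivial} if a component of $\RR^n\setminus C$ has nontrivial $k^{\rm th}$ homotopy group.

Ilmanen and White \cite{IW} proved that a $k$-nontrivial cone satisfies
\[
 \Theta(C)\ge d_k:=\Big(\frac{k}{2\pi e}\Big)^{k/2}\sigma_k ,
\]
where $\sigma_k$ is the area of the unit $k$-sphere. The numbers $d_k$ decrease from $d_1=1.520\ldots$ to $\sqrt2$, so every topologically nontrivial cone has density greater than $\sqrt2$. These constants are approached only as $n\to\infty$, along the Simons' cones
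\[
 C_{a,b}=\{(x,y)\in\RR^{a+1}\times\RR^{b+1}: b|x|^2=a|y|^2\},
 \qquad \Theta(C_{a,b})=\frac{d_a\,d_b}{d_{a+b}} .
\]
The fifth open problem in \cite{IW} asks for the optimal bound in each dimension. For area-minimizing cones, it is the following:

\begin{quote}
{\bf Q}. Among the $k$-nontrivial cones in $\RR^n$, does $C_{k,n-2-k}$ have the least density?
\end{quote}

The natural range is $k\le(n-2)/2$ (see section~\ref{Examples}). We show that the answer is yes for all such $k$ once $n$ exceeds an absolute constant.

\begin{theorem}\label{Main}
There is an integer $n_0$ with the following property. If $n\ge n_0$, if $1\le k\le(n-2)/2$, and if $C\subset\RR^n$ is $k$-nontrivial, then
\[
 \Theta(C)\ge\Theta(C_{k,n-2-k})=\frac{d_k\,d_{n-2-k}}{d_{n-2}} .
\]
Equality holds only if $C$ is congruent to $C_{k,n-2-k}$.
\end{theorem}

In terms of the link of the cone, this reads:

\begin{theorem1'}
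Let $n\ge n_0$ and $1\le k\le (n-2)/2$. Let $\Gamma$ be a closed embedded minimal hypersurface in $\partial\BB\subset\RR^n$ whose cone minimizes area. If a component of $(\partial\BB)\setminus\Gamma$ has nontrivial $k^{\rm th}$ homotopy group, then $\Gamma$ has at least the area of the minimal Clifford hypersurface $\Ss^k\times\Ss^{n-2-k}$, and equality holds only for that hypersurface.
\end{theorem1'}

Theorem~\ref{Main} follows from a gap theorem that is valid in every dimension.

\begin{theorem}\label{Gap}
There is a $\delta>0$, independent of $n$ and $k$, such that every $k$-nontrivial cone $C\subset \RR^n$ either is congruent to a Simons' cone $C_{a,b}$ or satisfies
\[
 \Theta(C)>d_k+\delta .
\]
\end{theorem}

\begin{corollary}
If a component of $\RR^n\setminus C$ is not contractible and $C$ is not a Simons' cone, then $\Theta(C)>\sqrt2+\delta$.
\end{corollary}

Two results since \cite{IW} bear on question Q. Bernstein and Wang \cite{BW} proved nearly sharp bounds for topologically nontrivial minimal cones of dimension at most six. The recent proof of the Solomon--Yau conjecture \cite{OA} shows that, in each dimension, the most balanced Simons' cone has the least density among all nonflat minimal hypercones with an isolated singularity. That gives the inequality in Theorem~\ref{Main} for $k=[(n-2)/2]$, with no hypothesis of minimization or topology. For every smaller $k$, the bound in Theorem~\ref{Main} is strictly larger than both that bound and $d_k$. We do not use \cite{BW} or \cite{OA}.

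We do not settle question Q for $n<n_0$, nor for minimal cones that fail to minimize area. The constants $\delta$ and $n_0$ come from arguments by contradiction and are not explicit.

Here is the idea of the proof. Ilmanen and White construct mean curvature flows that resemble $C$ at large scales and have a cylindrical singularity of Gaussian density at least $d_k$. If $\Theta(C)$ is close to $d_k$, such a flow is nearly self-similar at all scales. We show that it stays close to a quadric as the scale increases, so that $C$ is close to a quadric. We then show that $C$ is a quadric. Both steps rest on Theorem~\ref{Rigidity}, whose constants do not depend on $n$.

In a fixed dimension, cylinders are isolated among self-shrinkers by Colding, Ilmanen and Minicozzi \cite{CIM}. Colding and Minicozzi \cite{CM} proved \L ojasiewicz inequalities near cylinders, in which quadratic polynomials play a central role. See also Fang and Han \cite{FH} for cylinders over minimal cones. A gap that shrinks with the dimension would not suffice for Theorem~\ref{Main}. Our scheme, a Caccioppoli inequality followed by a blow-up of the height, goes back to De Giorgi and Allard, and Claim~\ref{Tilt} plays the part of the nonconcentration estimates of Simon \cite{Si}. Entropy is used to control polynomials on shrinkers in \cite{CM2}. Our substitute for dimension-dependent regularity theory is the sharp logarithmic Sobolev inequality of Brendle \cite{Br}. That inequality and the flows of \cite{IW} are recalled in appendix~\ref{appendix}.

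\section{The proof of Theorem~\ref{Main}}

\begin{proof}[Proof of Theorem~\ref{Main}, assuming Theorem~\ref{Gap}]
Regard $d_x=2\sqrt\pi\,(x/2e)^{x/2}/\Gamma(\frac{x+1}2)$ as a function of a real variable $x>0$. As in \cite[\S2]{OA},
\[
 (\log d_x)''=\frac1{2x}-\frac14\sum_{i\ge0}\Big(i+\frac{x+1}2\Big)^{-2}
 >\frac1{2x}-\frac14\int_{x/2}^\infty\frac{dt}{t^2}=0 .
\]
Hence, with $N=n-2$,
\begin{equation}\label{monotone}
 a\mapsto\Theta(C_{a,N-a})\ \text{ is strictly decreasing for } 1\le a\le N/2 .
\end{equation}
For $k\le N/2$ we have $\Theta(C_{k,N-k})-d_k\le d_1(d_{[N/2]}/\sqrt2-1)$. Choose $n_0$ so that the right side is less than $\delta$ for $n\ge n_0$.

Now suppose that $\Theta(C)\le\Theta(C_{k,N-k})$. By Theorem~\ref{Gap}, $C$ is congruent to $C_{a,N-a}$ for some $a\le N/2$. The components of its complement are homotopy equivalent to $\Ss^a$ and $\Ss^{N-a}$, so $a\le k$. By \eqref{monotone}, $a=k$.
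\end{proof}

\section{Fitting a Quadric to a Hypersurface}\label{Fitting}

Let $M$ be a smooth embedded hypersurface in $\RR^n$, with unit normal $\pm\nu$ and mean curvature vector $H$. For $z\in\RR^n$ and $\tau>0$, let $\mu_{z,\tau}$ be the area measure of $M$ multiplied by
\[
 (2\pi\tau)^{-(n-1)/2}e^{-|x-z|^2/2\tau}.
\]
The \emph{entropy} of $M$ is the supremum of the total masses of these measures. Put
\[
 \mu=\mu_{0,1},\qquad \phi=H+x^\perp .
\]
Thus $\phi=0$ on a minimal cone. We call $M$ \emph{admissible} if its entropy is at most $8/5$, if $\mu(M)\ge1$, if $\phi\in L^2(\mu)$, and if $\overline M\setminus M$ has $(n-3)$-dimensional measure zero. The last condition and the entropy bound provide the usual compactly supported cutoff functions that tend to $1$ and whose gradients tend to $0$ in $L^2(\mu)$.

Let $\gamma$ be the standard Gaussian measure on $\RR^n$. We write $\|\cdot\|$ and $\|\cdot\|_\mu$ for the norms of $L^2(\gamma)$ and $L^2(\mu)$, and $|\cdot|$ for the Hilbert--Schmidt norm of a matrix. Constants implied by $\lesssim$ and $O(\cdot)$ may depend on degrees of polynomials and on exponents, but \emph{never on $n$ or $M$}.

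For a polynomial $P$, let
\[
 LP=\Delta P-\nabla^2P(\nu,\nu)-x\cdot\nabla P ,
\]
where $\Delta$ and $\nabla$ are the Euclidean operators. If $v$ is locally Lipschitz, with $v$ and $\nabla^Mv$ of polynomial growth, then the first variation formula gives
\begin{equation}\label{ibp}
 \int\big(v\,LP+\nabla^Mv\cdot\nabla^MP\big)\,d\mu=-\int v\,\phi\cdot\nabla P\,d\mu .
\end{equation}

For $0<\tau<1$, let $\rho=\sqrt{1-\tau}$ and $\mu^y=\mu_{\rho y,\tau}$. Comparing densities, we see that
\begin{equation}\label{mehler}
 \iint h(x,\rho x+\sqrt\tau z)\,d\gamma(z)\,d\mu(x)
 =\tau^{-1/2}\iint h(x,y)\,d\mu^y(x)\,d\gamma(y).
\end{equation}
Therefore the Mehler operator $R_\tau h(x)=\int h(\rho x+\sqrt\tau z)\,d\gamma(z)$ satisfies
\begin{equation}\label{smoothing}
 \int|R_\tau h|^r\,d\mu\le\tfrac85\,\tau^{-1/2}\int|h|^r\,d\gamma\qquad(r\ge1).
\end{equation}
This operator multiplies Hermite polynomials of degree $d$ by $\rho^d$. By hypercontractivity, the $L^r(\gamma)$ norms on polynomials of bounded degree are equivalent, uniformly in $n$ (see \cite[Chapter 5]{Ja}). Hence, for scalar or vector valued polynomials,
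\begin{equation}\label{moments}
 \|P\|_{L^r(\mu)}+\|\nabla P\|_{L^r(\mu)}+\|\nabla^2P\|_{L^r(\mu)}\lesssim\|P\| .
\end{equation}
Note that \eqref{moments} uses only the entropy bound.

Let $\QQ$ be the space of even polynomials of degree at most $2$, with the inner product of $L^2(\gamma)$. Each $f\in\QQ$ is determined by a symmetric matrix $B$ and a number $\kappa$:
\[
 f=\tfrac12\big(B(x,x)-\tr B+\kappa\big),\qquad \|f\|^2=\tfrac12|B|^2+\tfrac14\kappa^2 .
\]
Suppose that $\|f\|=1$, so that $|B|\le\sqrt2$ and $|\kappa|\le2$. Define
\begin{gather*}
 G=\nabla f=Bx,\qquad W=|G|^2,\qquad T=\nabla^Mf,\\
 D=B^2-\kappa B,\qquad \omega=|B|^2-\kappa^2,\qquad S=W-2\kappa f,\\
 u=\kappa-B(\nu,\nu),\qquad q=\kappa W-B(G,G)=-(BD)(x,x).
\end{gather*}
Write $q=\lambda f+p$ with $\lambda\in\RR$ and with $p$ orthogonal to $f$ in $\QQ$. The polynomial $p$ measures how far the quadric $\{f=0\}$ is from being a self-shrinker. The matrix and number that determine $q$ are $-2BD$ and $-2\tr(BD)$, so
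\begin{equation}\label{qsmall}
 |\lambda|+\|p\|\lesssim|D| .
\end{equation}
Direct computation gives
\begin{gather}
 Lf+2f=u,\label{Lf}\\
 S=\omega+D(x,x)-\tr D,\qquad LS=2(\omega-S)-2D(\nu,\nu),\label{LS}\\
 |\nabla S|^2=4|Dx|^2=4\kappa q+4D(G,G).\label{gradS}
\end{gather}
Since $G-T$ is normal to $M$ and has squared length $W-|T|^2$,
\[
 Wu-q=2B(G,T)-B(T,T)-|T|^2B(\nu,\nu).
\]
Also $B(G,T)=Dx\cdot T+\kappa|T|^2$ and $Dx=(B-\kappa)G$. Thus
\begin{equation}\label{uq}
 |Wu-q|\lesssim(|Dx|+|T|)\,|T|\lesssim\sqrt W\,|T| .
\end{equation}

We work with the classes
\[
 \GG(\eta)=\{f\in\QQ:\ \|f\|=1,\ \omega\ge\tfrac12,\ |D|\le\eta\,\omega\}.
\]
They are invariant under $f\mapsto-f$. If $\Pi$ is an orthogonal projection of rank $j+1\ge2$, then the unit multiple of $|\Pi x|^2-j$ has $D=0$, $p=0$ and $\omega=4j/(2j+3)$. It therefore belongs to every $\GG(\eta)$.

In arguments by contradiction, we consider sequences in which $n$ may vary. We omit the index and pass to subsequences freely. A \emph{bounded polynomial} is a sequence of polynomials of bounded degree and bounded norm $\|\cdot\|$. A function is $o(1)$ if it tends to $0$ in $L^2(\mu)$. For functions with bounded moments of all orders, this is equivalent to convergence in measure, and also to convergence in every $L^r(\mu)$.

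\begin{lemma}\label{Trap}
If $\eta$ is sufficiently small and $\eta^{-2}$ is not an integer, then there is a $\vartheta=\vartheta(\eta)>0$ with the following property. If $f\in\GG(\eta)$ and $\|p\|\le\vartheta$, then every unit vector of $\QQ$ within distance $\vartheta$ of $f$ lies in $\GG(\eta)$.
\end{lemma}

\begin{proof}
First we show that $\omega\ge3/4$ on $\GG(\eta)$ if $\eta$ is small. Consider a sequence with $\omega\ge1/2$ and $|D|\to0$. If $\kappa\to0$, then $\omega\to2$. Otherwise $|B-\kappa\Pi|\to0$ for projections $\Pi$ of some fixed rank $m$. Then $\omega\to4(m-1)/(2m+1)$, which is positive and hence at least $4/5$.

The quantities $D$ and $\omega$ are uniformly Lipschitz in $f$. So if the lemma fails for such an $\eta$, there is a sequence in $\GG(\eta)$ with $\|p\|\to0$ and $|D|/\omega\to\eta$. The condition $\|p\|\to0$ says that
\begin{equation}\label{cubic}
 |B(2D+\lambda)|\to0,\qquad 2\tr(BD)+\lambda\kappa\to0 .
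\end{equation}
If $\lambda\to0$, then $|D|^2=\tr(B\cdot BD)-\kappa\tr(BD)\to0$, which is impossible. So we may assume that $\lambda$ has a nonzero limit. Then $0$ is a simple root of the limit of the cubics $\beta(2\beta^2-2\kappa\beta+\lambda)$. By \eqref{cubic}, the sum of the squares of the eigenvalues of $B$ near $0$ tends to $0$. The other eigenvalues are bounded in number. Thus, after rotation, $B$ converges in the Hilbert--Schmidt norm to a matrix of finite rank $m$.

For the limit, \eqref{cubic} gives $2D=-\lambda\Pi$, where $\Pi$ is the projection onto the range of $B$. It then gives $\tr B=\kappa$. Hence $\omega=\tr D=-m\lambda/2$, and $\eta=|D|/\omega=m^{-1/2}$, a contradiction.
\end{proof}

Consider now a sequence of admissible hypersurfaces with $\phi=o(1)$. Taking $v=P$ in \eqref{ibp}, we see that for bounded polynomials,
\begin{equation}\label{tangential}
 P=o(1)\quad\text{implies}\quad\nabla^MP=o(1).
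\end{equation}
Suppose also that $f\in\GG(\eta)$, with $\eta\to0$ and $f=o(1)$. Then \eqref{moments}, \eqref{LS} and \eqref{tangential} give
\begin{equation}\label{close}
 T=o(1),\quad Dx=o(1),\quad W=\omega+o(1),\quad G=\pm\sqrt\omega\,\nu+o(1).
\end{equation}

\begin{lemma}\label{Nondegenerate}
There is an $\eta_1>0$ with the following property. If $M$ is admissible, if $f\in\GG(\eta_1)$, and if $\|f\|_\mu+\|\phi\|_\mu\le\eta_1$, then $\|P\|\lesssim\|P\|_\mu$ for all $P\in\QQ$ orthogonal to $f$.
\end{lemma}

\begin{proof}
If not, there is a sequence as in \eqref{close}, together with unit vectors $P\in\QQ$ that are orthogonal to $f$ and satisfy $P=o(1)$.

We first show that for matrices $Q$ with $|Q|$ bounded,
\begin{equation}\label{linear}
 Qx=o(1)\quad\text{implies}\quad|Q|\to0 .
\end{equation}
By \eqref{tangential}, $\int(|Q|^2-|Q\nu|^2)\,d\mu\to0$. If $|Q|$ stays away from $0$, then the direction $e$ of some row of $Q$ satisfies $(e\cdot\nu)^2=1+o(1)$. The linear function $\ell=e\cdot G$ then satisfies $\ell^2-\omega=o(1)$. By \eqref{tangential}, $\ell\,\nabla^M\ell=o(1)$, so $\nabla^M\ell=o(1)$. Since $L\ell=-\ell$, \eqref{ibp} gives $\ell=o(1)$. This contradicts $\omega\ge1/2$ and $\mu(M)\ge1$, and so proves \eqref{linear}.

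Let $P$ be determined by $B'$ and $\kappa'$. By \eqref{tangential} and \eqref{close},
\[
 B'x=\alpha(x)\,G+o(1),\qquad\text{where }\alpha(x)=\omega^{-1}B'x\cdot G .
\]
Apply $B-\kappa$. The matrix $Q=(B-\kappa)B'$ satisfies $Qx=\alpha\,Dx+o(1)=o(1)$, so $|Q|\to0$. Consequently
\[
 \omega\,\alpha(x)=(Qx\cdot x-\tr Q)+2\kappa P+\tr(BB')-\kappa\kappa'
 =\tr(BB')-\kappa\kappa'+o(1).
\]
Thus $\alpha=\alpha_0+o(1)$ for bounded constants $\alpha_0$, and \eqref{linear} gives $|B'-\alpha_0B|\to0$. So the distance in $\QQ$ from $P-\alpha_0f$ to the constants tends to $0$. Since $P-\alpha_0f=o(1)$, it follows that $\|P-\alpha_0f\|\to0$. That is impossible, because $P$ is a unit vector orthogonal to $f$.
\end{proof}

A \emph{best quadric} for $M$ is a minimizer of $\|\cdot\|_\mu$ on the unit sphere of $\QQ$. Let $f$ be as in Lemma~\ref{Nondegenerate} and let $f'$ be a best quadric. Applying the lemma to the component of $f'$ orthogonal to $f$ gives
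\begin{equation}\label{nearby}
 \min_\pm\|f'\pm f\|\lesssim\|f\|_\mu .
\end{equation}

\section{Rigidity of Quadrics}

\begin{theorem}\label{Rigidity}
There is an $\eta_2>0$, independent of $n$, with the following property. Let $M$ be admissible and let $f$ be a best quadric for $M$. If $f\in\GG(\eta_2)$ and $\|f\|_\mu\le\eta_2$, then
\[
 \|f\|_\mu+\|p\|\le\|\phi\|_\mu^{1/3}.
\]
In particular, if $\phi=0$, then $M\subset\{f=0\}$ and $p=0$.
\end{theorem}

\begin{proof}
Suppose not. Then there is a sequence with $\omega\ge1/2$, $|D|\to0$, $\|f\|_\mu\to0$, and
\[
 \|\phi\|_\mu<E^3,\qquad\text{where }E=\|f\|_\mu+\|p\| .
\]
By \eqref{qsmall}, $E\to0$, so \eqref{close} holds. We will show that $g=f/E$ has bounded energy and norm tending to $1$, but is asymptotically orthogonal to all polynomials. That will force $M$ to have two sheets, contrary to the entropy bound.

\begin{claim}\label{Tilt}
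$\|T\|_\mu\lesssim E$ and $\|u\|_{L^{3/2}(\mu)}\lesssim E$.
\end{claim}

The difficulty comes from the region where $W$ is small. Let
\[
 Z=|S|+|f|+\sqrt E,\qquad v=\frac{f^2+p^2}{Z}+\frac{E^2}{Z^3}.
\]
Then
\begin{equation}\label{gradv}
 |\nabla^Mv|\le2\sqrt{v/Z}\,\big(|T|+|\nabla p|\big)+3\,(v/Z)\big(|\nabla S|+|T|\big).
\end{equation}
On the set where $|p|\le E^{3/4}$, we have $v\le3Z$. On that set, \eqref{qsmall}, \eqref{gradS} and the inequality $W\le4Z$ also give $|\nabla S|^2\le\theta Z$, for numbers $\theta\to0$. So, on that set,
\[
 |\nabla^Mv|\,|\nabla S|\lesssim\sqrt\theta\,\big(v+|T|^2+|\nabla p|^2\big).
\]
By \eqref{moments}, the complementary set has measure $O(E^r)$ for every $r$. Since $v/Z\le2+p^2/E$, the right side of \eqref{gradv} has bounded moments, and so does $v$. Thus \eqref{ibp} with $P=S$ gives
\[
 \int v\,LS\,d\mu\lesssim\sqrt\theta\Big(\int v\,d\mu+\|T\|_\mu^2+E^2\Big)+E^3 .
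\]
By \eqref{LS}, $LS\ge\frac12-2Z$. Considering $Z\le1/8$ and $Z>1/8$ separately, we find that $2Zv\le2f^2+2p^2+\frac14v+128E^2$. Therefore
\begin{equation}\label{hardy}
 \int v\,d\mu\lesssim E^2+\sqrt\theta\,\|T\|_\mu^2 .
\end{equation}

Next, we have everywhere on $M$
\begin{equation}\label{ubound}
 |u|\lesssim(\sqrt v+|T|)/\sqrt Z .
\end{equation}
Indeed, if $|f|$ or $\sqrt E$ is at least $Z/20$, then $v/Z\gtrsim1$, while $|u|\le4$. Otherwise $|S|\ge9Z/10$ and $|2\kappa f|\le Z/5$. Since $W=S+2\kappa f\ge0$, this forces $W\ge Z/2$. Then \eqref{ubound} follows from \eqref{uq} and $|q|\lesssim|p|+|f|\lesssim\sqrt{vZ}$.

By \eqref{ibp}, \eqref{Lf} and \eqref{ubound},
\[
 \|T\|_\mu^2=2\|f\|_\mu^2-\int fu\,d\mu+O(E^3)
 \lesssim E^2+\int\big(v+\sqrt v\,|T|\big)\,d\mu .
\]
Together with \eqref{hardy}, this gives $\|T\|_\mu\lesssim E$ and $\int v\,d\mu\lesssim E^2$. In particular, $\int Z^{-3}\,d\mu\lesssim1$. The bound for $u$ now follows from \eqref{ubound} and H\"older's inequality. This proves Claim~\ref{Tilt}.

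\begin{claim}\label{Orthogonal}
$\|g\|_\mu\to1$, and $\int gP\,d\mu\to0$ for every bounded polynomial $P$.
\end{claim}

The functions $g$, $T/E$ and $p/E$ are bounded in $L^2(\mu)$. So by \eqref{qsmall}, \eqref{uq} and \eqref{close}, the function $(u-p/\omega)/E$ tends to $0$ in measure. It is bounded in $L^{3/2}(\mu)$, so it tends to $0$ in $L^{4/3}(\mu)$. Define
\[
 \Aa P=x\cdot\nabla P-\Delta P+\omega^{-1}\nabla^2P(G,G).
\]
This operator does not raise degrees, it takes bounded polynomials to bounded polynomials, and it preserves $\QQ$. By \eqref{close}, $LP=-\Aa P+o(1)$. Using \eqref{ibp} twice, and then \eqref{Lf}, we get
\begin{equation}\label{weak}
 \int g\,(2-\Aa)P\,d\mu-\frac1{\omega E}\int pP\,d\mu\to0
\end{equation}
for every bounded polynomial $P$.

Since $f$ is a best quadric, $\int fP\,d\mu=\|f\|_\mu^2\int fP\,d\gamma$ for $P\in\QQ$. Hence $\int gP\,d\mu\to0$ for bounded $P\in\QQ$. Taking $P=p/E$ in \eqref{weak} gives $\|p\|_\mu/E\to0$. By Lemma~\ref{Nondegenerate}, $\|p\|/E\to0$. Thus $\|g\|_\mu\to1$, and \eqref{weak} becomes
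\begin{equation}\label{weak2}
 \int g\,(2-\Aa)P\,d\mu\to0 .
\end{equation}
Since $\Aa P=P$ for linear $P$, the claim holds for degrees at most $2$.

We continue by induction on the degree $d\ge3$. Choose coordinates in which $B$ is diagonal, with entries $\beta_i$. Modulo polynomials of lower degree, $\Aa$ multiplies the Hermite polynomial with leading term $x_{i_1}\cdots x_{i_d}$ by
\[
 d+\omega^{-1}\sum_{a\ne b}\beta_{i_a}\beta_{i_b}.
\]
Each $\beta_i$ is within $|D|^{1/2}$ of $0$ or of $\kappa$. So these factors are all at least $5/2$, far enough along the sequence. Hence every bounded polynomial of degree $d$ has the form $(2-\Aa)P'+P''$, where $P'$ and $P''$ are bounded and $\deg P''<d$. By \eqref{weak2} and induction, Claim~\ref{Orthogonal} follows.

\begin{claim}\label{Spread}
$\int|g|\,d\mu\gtrsim1$. Furthermore, for each fixed $\tau\in(0,1)$,
\[
 \int\Big|\int g\,d\mu^y\Big|\,d\gamma(y)\to0 .
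\]
\end{claim}

Let $h=\min(|g|,E^{-2})$. By \eqref{moments}, $|g|-h=o(1)$, so $\|h\|_\mu\to1$. Also $\|\nabla^Mh\|_\mu\lesssim1$ by Claim~\ref{Tilt}, and $\|h\phi\|_\mu\le E$. By Theorem~\ref{LSI}, $\int h^2\log h^2\,d\mu$ is bounded above. Thus $h^2$ is uniformly integrable, and the first assertion follows.

By \eqref{mehler}, the second assertion says that $\int g\,R_\tau\chi\,d\mu\to0$ whenever $|\chi|\le1$. Write $\chi=\chi'+\chi''$, where $\chi'$ is the projection of $\chi$ onto the polynomials of degree at most $d$. The contribution of $\chi'$ tends to $0$ by Claim~\ref{Orthogonal}. Write $R_\tau$ as the square of a Mehler operator and apply \eqref{smoothing} to one factor. This shows that $\|R_\tau\chi''\|_\mu\le c(\tau)\rho^{d/2}$. Since $d$ is arbitrary, Claim~\ref{Spread} is proved.

\begin{claim}\label{Sheets}
Far enough along the sequence, the entropy of $M$ exceeds $8/5$.
\end{claim}

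Let $\tau$ be a small fixed number, to be chosen. The implied constants below do not depend on it. Write $\avg h$ for either side of \eqref{mehler}, and let $y=\rho x+\sqrt\tau z$. The variable $\xi=|z\cdot\nu(x)|$ is independent of $x$ and is distributed as the modulus of a standard normal variable. We have
\begin{gather*}
 \sqrt\tau\,\Big(H+\frac{(x-\rho y)^\perp}\tau\Big)=\sqrt\tau\,\phi-\rho z^\perp,\\
 f(y)=\rho^2f(x)+\tau f(z)+\rho\sqrt\tau\,G(x)\cdot z .
\end{gather*}
By the second identity and \eqref{close}, the function
\[
 X(x,y)=\sqrt\tau\,|\phi|+\Big|\frac{|f(y)|}{\sqrt{\omega\tau}}-\rho\,\xi\Big|
\]
satisfies $\limsup\avg{X^2}\lesssim\tau$. Let $Y=\{y:f(y)^2\le\omega\tau/10\}$. By the first identity,
\begin{equation}\label{error}
 \frac\tau2\Big|H+\frac{(x-\rho y)^\perp}\tau\Big|^2\le X^2+\frac1{10}\qquad\text{for }y\in Y .
\end{equation}
If $\xi\le1/10$ and $X\le1/10$, then $y\in Y$. So by Claim~\ref{Spread} and the Cauchy--Schwarz inequality, there is a constant $K\ge1$, independent of $\tau$, such that
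\[
 \avg{|g|\,1_Y}\ge6/K
\]
for all small $\tau$, far enough along the sequence. Also $\avg{1+g^2}\le3$. Thus the functions $I(y)=\int|g|\,d\mu^y$ and $J(y)=\int(1+g^2)\,d\mu^y$ satisfy
\begin{equation}\label{IJ}
 \tau^{-1/2}\int_Y(I-J/K)\,d\gamma\ge3/K .
\end{equation}

Divide $(0,\frac1{6K})$ into $[\tau^{-1/3}]$ equal intervals. One of them, $(a,b)$, satisfies $\mu\{a<|g|<b\}\lesssim\tau^{1/3}$. Let $\psi_\pm$ be the function of $g$ that is $0$ where $\pm g\le a$, is $1$ where $\pm g\ge b$, and is affine in between. Let
\[
 \EE(y)=\Big|\int g\,d\mu^y\Big|
 +\int\Big(X^2+1_{\{a<|g|<b\}}+2\tau|\nabla^M\psi_+|^2+2\tau|\nabla^M\psi_-|^2\Big)d\mu^y .
\]
By \eqref{mehler} and Claims~\ref{Tilt} and~\ref{Spread}, $\limsup\tau^{-1/2}\int\EE\,d\gamma\lesssim\tau^{1/3}$. So if $\tau$ is small enough, then far enough along the sequence, \eqref{IJ} gives a point $y\in Y$ with
\[
 I(y)>J(y)/K+360K\,\EE(y).
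\]

Fix that point, and let $m_\pm=\int\psi_\pm^2\,d\mu^y$. Since $|\int g\,d\mu^y|\le I/3$ and $J\le KI$, the positive and negative parts $g_\pm$ of $g$ satisfy
\[
 \frac I3\le\int g_\pm\,d\mu^y\le\frac J{6K}+\sqrt{m_\pm J}\le\frac I6+\sqrt{m_\pm KI}.
\]
Hence $m_\pm\ge I/(36K)>10\,\EE$. Now apply Theorem~\ref{LSI} to $\psi_\pm$ and $\mu^y$. Since $-\psi_\pm^2\log\psi_\pm^2\le1_{\{a<|g|<b\}}$, we get from \eqref{error} that
\[
 -m_\pm\log m_\pm\le\EE+m_\pm/10\le m_\pm/5 .
\]
Because $\psi_+\psi_-=0$, it follows that
\[
 \mu^y(M)\ge m_++m_-\ge2e^{-1/5}>8/5 .
\]
This proves Claim~\ref{Sheets}, which contradicts the admissibility of $M$.
\end{proof}

\section{The proof of Theorem~\ref{Gap}}

\begin{proof}[Proof of Theorem~\ref{Gap}]
Fix an $\eta\le\min(\eta_1,\eta_2)$ to which Lemma~\ref{Trap} applies. We take $\delta$ small, depending only on $\eta$ and on absolute constants. In particular, $d_1+2\delta<8/5$. Suppose that $C$ is $k$-nontrivial and that $\Theta(C)\le d_k+\delta$.

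\begin{claim}\label{Improve}
Let $M$ be admissible, with $\|\phi\|_\mu^2\le7\delta$. Suppose that some $f\in\GG(\eta)$ satisfies $\|f\|_\mu\le\delta^{1/15}$ and $\|p\|\le\delta^{1/7}$. Then every best quadric $f'$ for $M$ lies in $\GG(\eta)$, and
\[
 \|f'\|_\mu+\|p'\|\le\|\phi\|_\mu^{1/3}\le\delta^{1/7},
\]
where $p'$ is the polynomial associated to $f'$.
\end{claim}

Indeed, by \eqref{nearby}, one of $\pm f'$ is within $O(\delta^{1/15})$ of $f$. So $f'\in\GG(\eta)$ by Lemma~\ref{Trap}, and Theorem~\ref{Rigidity} applies.

Now let $M_i(t)$, $x_i$ and $j=j(i)\le k$ be as in Theorem~\ref{Flows}. For $-2\le t\le0$ and $i$ large, $M_i(t)$ is a small smooth graph over $C$ in the annulus $1/2\le|x|\le3/4$. Cut off the graph function in that annulus, and extend the surface by $C$ outside it. We obtain surfaces $N_i(t)$ without boundary. They satisfy Brakke's inequality with an additional normal velocity, which is supported in the annulus and has size at most $\epsilon_i\to0$.

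By Huisken's monotonicity formula, for $-1\le t<0$ each Gaussian area of $N_i(t)$ is at most $e^{\epsilon_i^2}$ times a Gaussian area of $N_i(-2)$ with variance at least $2$. The surfaces $N_i(-2)$ converge to $C$ and agree with it outside $\BB$, and the entropy of $C$ is $\Theta(C)$. So for $i$ large, the surfaces $N_i(t)$ have entropy at most $d_k+2\delta\le d_j+2\delta$.

Fix such an $i$, with $\epsilon_i^2\le\delta$. For $s\ge0$, let
\[
 \Sigma_s=e^{s}\big(N_i(-\tfrac12e^{-2s})-x_i\big),
\]
and let $\mu_s$ be the measure $\mu$ of $\Sigma_s$. These surfaces move with normal velocity $\phi+w$, where $|w|\le\epsilon_ie^{-s}$. Thus, for $s\le s'$ and for nonnegative $\chi$ that are bounded and have gradient of polynomial growth,
\begin{equation}\label{brakke}
 \mu_{s'}(\chi)-\mu_s(\chi)\le\int_s^{s'}\!\!\int(\nabla\chi-\chi\phi)\cdot(\phi+w)\,d\mu_t\,dt .
\end{equation}
As $s\to\infty$, $\mu_s(1)$ tends to the Gaussian density $d_j$. Taking $\chi=1$, we obtain
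\begin{equation}\label{pinched}
 d_j-\delta\le\mu_s(1)\le d_j+2\delta,\qquad\int_0^\infty\|\phi\|_{\mu_s}^2\,ds\le6\delta .
\end{equation}

\begin{claim}\label{Slow}
If $f\in\QQ$ is a unit vector, if $0\le s\le s'\le s+2$, and if $\|f\|_{\mu_{s'}}\le\delta^{1/7}$, then $\|f\|_{\mu_s}\le\delta^{1/15}$.
\end{claim}

Take $\chi=1/(1+f^2)$ in \eqref{brakke}. Since $|\nabla\chi|\le|\nabla f|$, it follows from \eqref{moments} and \eqref{pinched} that
\[
 \mu_s(1-\chi)\le\mu_{s'}(1-\chi)+O(\sqrt\delta)\lesssim\delta^{2/7}.
\]
By the Cauchy--Schwarz inequality, $\|f\|_{\mu_s}^4\le\mu_s(1-\chi)\,\mu_s(f^2+f^4)\lesssim\delta^{2/7}$. This proves the claim.

Call $s$ \emph{good} if some $f\in\GG(\eta)$ satisfies $\|f\|_{\mu_s}+\|p\|\le\delta^{1/7}$. Along a sequence $s\to\infty$, the $\Sigma_s$ converge to a cylinder $|\Pi x|^2=j$. By \eqref{moments}, the integrals of polynomials converge as well. Hence there are arbitrarily large good values of $s$.

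By the last assertion of Theorem~\ref{Flows}, for almost every $s$ the singular set of $\Sigma_s$ has dimension at most $n-4$. So by \eqref{pinched}, for each integer $m\ge0$ we can choose $s_m\in[m,m+1]$ such that the regular part of $\Sigma_{s_m}$ is admissible and has $\|\phi\|_\mu^2\le7\delta$. By Claims~\ref{Improve} and~\ref{Slow}, if $s'$ is good and $s'-2\le s_m\le s'$, then $s_m$ is good. By downward induction, $s_0$ is good. Applying Claim~\ref{Slow} once more, we get $f\in\GG(\eta)$ with
\[
 \|f\|_{\mu_0}\le\delta^{1/15},\qquad\|p\|\le\delta^{1/7}.
\]

Now let $i\to\infty$, with $n$ fixed. The surfaces $\Sigma_0$ converge to $C$, and a subsequence of the polynomials $f$ converges. So the hypotheses of Claim~\ref{Improve} hold for $M=C\setminus\{0\}$, on which $\phi=0$. We conclude that there is an $f\in\GG(\eta)$ that vanishes on $C$ and has $p=0$.

It remains to identify $C$. Since $f(0)=0$, we have $\kappa=\tr B$ and $f=\frac12B(x,x)$. The rank of $B$ is at least $2$, because $\omega>0$. Since $f$ vanishes on a hypersurface, $B$ is therefore indefinite. As $p=0$, the nonzero eigenvalues of $B$ are roots of $2\beta^2-2\kappa\beta+\lambda$. Thus there are exactly two of them, $\beta_+>0>\beta_-$, and $\beta_++\beta_-=\kappa=\tr B$. If their multiplicities are $a+1$ and $b+1$, then
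\[
 a\beta_++b\beta_-=0 .
\]
If $a=b=0$, then $C$ lies in a union of two hyperplanes, which is impossible for a cone with an isolated singularity. So $a,b\ge1$, and $\{f=0\}$ is congruent to $C_{a,b}\times\RR^l$ for some $l\ge0$. The regular part of that cone is connected, so $C=\{f=0\}$. Finally, $l=0$ because the singularity of $C$ is isolated.
\end{proof}

\section{Examples}\label{Examples}

For $n\ge9$, all the cones $C_{a,b}\subset\RR^n$ minimize area (see \cite{La}). The cone $C_{k,n-2-k}$ is $k$-nontrivial, so the bound in Theorem~\ref{Main} is attained for each $k$.

The Simons' cones must be excepted in Theorem~\ref{Gap}, since $\Theta(C_{k,b})\to d_k$ as $b\to\infty$. Theorem~\ref{Gap} shows that no other $k$-nontrivial cones have densities approaching $d_k$.

Question Q needs a restriction on $k$. Suppose that $n\ge9$ and $n/2\le k\le n-3$. The cone $C_{k-1,n-1-k}$ is $k$-nontrivial because $\pi_k(\Ss^{k-1})\ne0$. By \eqref{monotone} and the symmetry of $\Theta(C_{a,b})$ in $a$ and $b$, its density is less than that of $C_{k,n-2-k}$.

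\section{Open Problems}

\begin{enumerate}
\item Answer question Q in the remaining dimensions $n<n_0$. A first step would be to find explicit values for $\delta$ and $n_0$.
\item Decide whether Theorems~\ref{Main} and~\ref{Gap} hold for minimal cones that do not minimize area. Our proofs use minimization only through Theorem~\ref{Flows}.
\item Find the optimal $\delta$ in Theorem~\ref{Gap}.
\end{enumerate}

\appendix

\section{Mean curvature flow and the logarithmic Sobolev inequality}\label{appendix}

Here we state the two geometric results on which the proofs depend. The first collects what is established in the proofs of Theorems 1 and 2 of \cite{IW} and in the appendix to that paper.

\begin{theorem}[Ilmanen--White]\label{Flows}
Let $C\subset\RR^n$ be a $k$-nontrivial area-minimizing hypercone with an isolated singularity at the origin. Then there are multiplicity-one Brakke flows $t\in\RR\mapsto M_i(t)$ in $\BB$, with boundaries in $\partial\BB$, that have the following properties:
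\begin{enumerate}
\item As $i\to\infty$, they converge to the static multiplicity-one flow $C\cap\BB$. In the interior of $\BB$, the convergence is smooth away from the origin.
\item The $i^{\rm th}$ flow has a singular point $(x_i,0)$, with $x_i\to0$, at which a tangent flow is a multiplicity-one shrinking cylinder $\Ss^j\times\RR^{n-1-j}$ with $1\le j\le k$. The Gaussian density there is $d_j$.
\item The spacetime singular set of each flow has parabolic Hausdorff dimension at most $n-2$.
\end{enumerate}
\end{theorem}

The second is \cite[Corollary 2]{Br}, translated and rescaled. The notation is that of section~\ref{Fitting}.

\begin{theorem}[Brendle]\label{LSI}
Let $M$ be admissible, let $h$ be a bounded, locally Lipschitz function on $M$, and let $m=\int h^2\,d\mu_{z,\tau}$. Then
\[
 \int h^2\log h^2\,d\mu_{z,\tau}-m\log m
 \le\int\Big(2\tau|\nabla^Mh|^2+\frac\tau2\,h^2\Big|H+\frac{(x-z)^\perp}\tau\Big|^2\Big)d\mu_{z,\tau}.
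\]
\end{theorem}

Brendle proves this for positive smooth functions on closed submanifolds of any codimension. Each compact subset of $M$ has a neighborhood in $M$ that is part of a closed submanifold of a larger Euclidean space. By approximation, the inequality therefore holds for compactly supported Lipschitz $h$. The cutoff functions of section~\ref{Fitting} then give the stated form.

\end{document}
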